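\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\IC}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\sv}{\mathsf v}
\newcommand{\su}{\mathsf u}
\newcommand{\sM}{\mathsf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\eins}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
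\title[The Exact Rate of Convergence to the Circular Law]{The Exact Rate of Convergence to the Circular Law via Gaussian Smoothing of Log-Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of convergence to the Circular Law in the Kolmogorov distance over balls. For complex i.i.d.\ matrices with finite moments this distance equals $(2\pi n)^{-1/2}+\mathcal O(n^{-3/4+\epsilon})$ with overwhelming probability. In the bulk it is $n^{-3/4+o(1)}$, the smallest order that any $n$ points can achieve. The upper bounds follow from a perimeter law for the number of eigenvalues in a domain, valid on all scales and across the edge. For real matrices the same rates hold for balls of bounded radius. For entries that are merely independent we obtain the same constant with a weaker error term.
\end{abstract}
\maketitle

\section{Introduction}

After scaling, the eigenvalues of a large matrix with independent standardized entries fill the unit disc uniformly. This Circular Law goes back to Ginibre \cite{Gin}, Girko \cite{Gir} and Bai \cite{Bai}, and Tao and Vu \cite{TV10} proved it for i.i.d.\ entries with two moments. We study the speed of this convergence.

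Let $X$ be a random $n\times n$ matrix and $A=X/\sqrt n$. Let $\mu_n$ be the empirical distribution of the eigenvalues of $A$ and $\mu_\infty$ the uniform distribution on $B_1(0)$. Put
\[
D_n=\sup_B\abs{\mu_n(B)-\mu_\infty(B)},
\]
where $B$ runs over all balls. We write $D_n^{r}$ if the radius is at most $r$, and $D_n^\circ$ if $B\subseteq B_{1-\tau}(0)$ for a fixed $\tau\in(0,1)$. The same supremum over the quadrants $(-\infty,s]+\ii(-\infty,t]$ is called $d_n$.

\begin{definition}
Assume $\IE X_{ij}=0$, $\IE\abs{X_{ij}}^2=1$ and $\sup_{n,i,j}\IE\abs{X_{ij}}^p<\infty$ for all $p$. Put $\theta_{ij}=\IE X_{ij}^2$.
\begin{enumerate}
\item[(A)] holds if all the variables $\Re X_{ij},\Im X_{ij}$ are independent.
\item[(I)] holds if the entries are independent copies of a fixed variable, which is real (\emph{real case}) or has $\theta_{ij}=0$ (\emph{complex case}).
\end{enumerate}
\end{definition}

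An event holds with overwhelming probability (w.o.p.) if it fails with probability $\mathcal O(n^{-Q})$ for every $Q$. We write $\xi\prec\xi'$ or $\xi=\mathcal O_\prec(\xi')$ if $\abs\xi\le n^\epsilon\xi'$ w.o.p.\ for every $\epsilon>0$, and $\lesssim$, $\asymp$ for estimates up to constants.

G\"otze and Jalowy \cite{GJ} proved $D_n,d_n\prec n^{-1/2}$ under (A). They also showed that the mean spectral distribution $\bar\mu_n$ of the complex Ginibre ensemble satisfies
\begin{equation}\label{eq:gin}
\sup_B\abs{(\mu_\infty-\bar\mu_n)(B)}=(\mu_\infty-\bar\mu_n)(B_1(0))=\frac{n^n}{e^nn!}=\frac1{\sqrt{2\pi n}}+\mathcal O(n^{-3/2}),
\end{equation}
and that the difference is exponentially small in the bulk. Jalowy \cite{Jal} obtained $D_n^\circ\lesssim n^{-1/2}\log^2n$ w.o.p.\ under weaker moment assumptions, and the rate $\sqrt{\log n/n}$ for Ginibre matrices and centered balls. These bounds allow the errors made along the boundary of a ball to add up. We show that they cancel, so that $D_n$ is governed by the deterministic edge effect \eqref{eq:gin}.

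We close the introduction with the results that we import. For $\eta>0$ let
\[
G=\begin{pmatrix}-\ii\eta&A-z\\(A-z)^*&-\ii\eta\end{pmatrix}^{-1},\qquad
\sM=\begin{pmatrix}\ii\sv&-z\su\\-\bar z\su&\ii\sv\end{pmatrix},
\]
where $\su,\sv>0$ solve $\su=(\abs z^2+(\eta+\sv)^2)^{-1}$ and $\sv=(\eta+\sv)\su$. Thus $\sv^2+\abs z^2\su^2=\su\le1$. Let $\av{\cdot}$ be the normalized trace.

\begin{proposition}[\cite{AEK18,AEK21,AEKN,TV08}]\label{prop:LL}
Assume (A) or (I). There is $\tau_0>0$ such that for each $\epsilon>0$, uniformly in $\abs z\le1+2\tau_0$ and $\eta\le\tau_0$ with $n\eta\sv\ge n^\epsilon$,
\[
\max_{i,j}\abs{(G-\sM)_{ij}}\prec\sqrt{\frac{\sv}{n\eta}},\qquad \abs{\av G-\ii\sv}\prec\frac1{n\eta}.
\]
If also $\abs z^2\ge1+(n^\epsilon\eta)^{2/3}$, the second bound gains a factor $n^{-\epsilon'}$ with $\epsilon'>0$. W.o.p.\ $\norm A\le3$ and $s_{\min}(A-z)\gtrsim1$ for all $\abs z\ge1+\tau_0$. Finally, $\log(2+1/s_{\min}(A-z))\prec1$ for each deterministic bounded $z$.
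\end{proposition}

For the last statement under (A) see also \cite[Appendix]{GJ}.

\begin{proposition}[{\cite[Section 3.3]{CEX}}]\label{prop:CEX}
Assume (I). For $(z_1,\eta_1)$ and $(z_2,\eta_2)$ in the range of Proposition \ref{prop:LL}, the corresponding resolvents satisfy
\[
\av{\Im G_1\Im G_2}\prec\frac{\sv_1\sv_2}{\abs{z_1-z_2}^2}.
\]
\end{proposition}

Section \ref{sec:main} states the results, and Sections \ref{sec:smooth} and \ref{sec:rates} prove them. The consequences of the two propositions that we need are derived in the appendix.

\section{Main Results}\label{sec:main}

\subsection{Smoothing Estimates}
Our tool is the smoothed logarithmic potential
\[
\Lambda_\sigma(Y)=\IE\log\abs{\det(Y+\sqrt\sigma\,\mathcal G)}^2,\qquad Y\in\IC^{n\times n},
\]
where $\mathcal G$ has independent standard complex Gaussian entries. Let $\partial_{ij},\bar\partial_{ij}$ be the Wirtinger derivatives in $Y_{ij}$, and $\bar\nabla=(\bar\partial_{ij})_{ij}$. By $\cD^m_{ij}$ we mean any product of $m$ factors $\partial_{ij}$ or $\bar\partial_{ij}$, and $\cD^m$ is the array of these. The derivatives $\partial_z,\bar\partial_z$ refer to the shift $Y-z$. We write $\norm\cdot$ for the operator norm and $\norm\cdot_p$ for the entrywise $\ell^p$ norm.

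Let $Y=\sum_k\sqrt{w_k}\,u_kv_k^*$ be a singular value decomposition with $w_1\le\dots\le w_n$. For $c>0$ put $g_k=\sqrt{w_k+c}$ and
\begin{gather*}
R=(YY^*+c)^{-1},\qquad\tilde R=(Y^*Y+c)^{-1},\qquad
\rho=\max_i\max\{(R^{1/2})_{ii},(\tilde R^{1/2})_{ii}\},\\
\vartheta=\sum_{k,l}\frac{\abs{u_k^*v_l}^2}{g_k^2+g_l^2},\qquad
\norm M_R^2=\sum_{k,l}\min(g_k,g_l)^2\abs{u_k^*Mv_l}^2 .
\end{gather*}
Separating the terms with $g_k\le g_l$ from the others, every matrix $M$ splits as
\begin{equation}\label{eq:split}
M=R^{1/2}M_1+M_2\tilde R^{1/2},\qquad\norm{M_1}_2^2+\norm{M_2}_2^2=\norm M_R^2 .
\end{equation}
Let $\beta$ be the supremum of $\abs{\sum_{ij}\bar\theta_{ij}M_{ij}K_{ij}}$ over $\norm M_R\le1$ and $K=\sum_k\kappa_ku_kv_k^*$ with $\abs{\kappa_k}\le1/g_k$.

\begin{theorem}\label{thm:smooth}
Let $Y$ and $\sigma>0$ be arbitrary, and let $c\ge\sigma$ solve $c^{-1}+\tr R=\sigma^{-1}$. Put $\omega=\max_i\max\{(n\sigma)^{-1},R_{ii},\tilde R_{ii}\}$. With constants depending only on $m\ge1$,
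\begin{enumerate}[(a)]
\item $\norm{\cD^m\Lambda_\sigma}_\infty\lesssim\rho^m$,
\item $\norm{\partial_z\bar\nabla\Lambda_\sigma}_R\lesssim\sqrt\vartheta$ and $\norm{\partial_z\bar\partial_z\bar\nabla\Lambda_\sigma}_R\lesssim\vartheta$,
\item $\norm{\partial_z\cD^m\Lambda_\sigma}_2\lesssim\sqrt{\vartheta n\omega}\,\rho^{m-1}$ and $\norm{\partial_z\cD^3\Lambda_\sigma}_1\lesssim\sqrt\vartheta\,n\omega\rho$,
\item $\abs{\partial_z\sum_{ij}\bar\theta_{ij}\bar\partial_{ij}^2\Lambda_\sigma}\lesssim\sqrt\vartheta\,\beta$.
\end{enumerate}
\end{theorem}

These estimates are deterministic, so they do not distinguish between bulk and edge.

\subsection{Rate of Convergence}

\begin{theorem}\label{thm:rate}
Assume (I). In the complex case
\[
D_n=\frac1{\sqrt{2\pi n}}+\mathcal O_\prec(n^{-3/4}),\qquad d_n\prec n^{-3/4}.
\]
In the real case $D_n^r=(2\pi n)^{-1/2}+\mathcal O_\prec(\sqrt r\,n^{-3/4})$ for $1\le r\le\sqrt n$. In both cases, for every $\epsilon>0$, w.o.p.
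\[
n^{-3/4-\epsilon}\le D_n^\circ\le n^{-3/4+\epsilon}.
\]
\end{theorem}

In particular $\sqrt{2\pi n}\,D_n\to1$ almost surely in the complex case. The constant persists under the hypothesis of \cite{GJ}.

\begin{theorem}\label{thm:rateA}
Assume (A) and fix $r\ge1$. Then w.o.p.
\[
\Big|D_n^r-\frac1{\sqrt{2\pi n}}\Big|\le n^{-1/2-1/300},\qquad D_n^\circ\le n^{-1/2-1/300}.
\]
The first bound holds for $D_n$ itself provided that
\begin{equation}\label{eq:nonreal}
\limsup_{n\to\infty}\ n^{-2}\sum_{i,j}\abs{\theta_{ij}}^2<1 .
\end{equation}
\end{theorem}

Call a Jordan domain $\Omega\subseteq B_4(0)$ \emph{regular} if its boundary has length at most $C_0r$ inside every ball of radius $r$. Here $C_0\ge2\pi$ is a fixed constant, so convex domains are regular. The upper bounds in Theorem \ref{thm:rate} come from the following perimeter law.

\begin{theorem}\label{thm:count}
Assume (I). In the complex case, uniformly in regular domains $\Omega$,
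\[
n\abs{\mu_n(\Omega)-\bar\mu_n(\Omega)}\prec1+\big(\sqrt n\,\abs{\partial\Omega}\big)^{1/2}.
\]
In the real case the same holds after adding $\sqrt n\int_{\partial\Omega}(1+\sqrt n\abs{\Im z})^{-2/3}\abs{dz}$ on the right. In both cases the bound for a ball of radius $r$ is $1+(r\sqrt n)^{1/2}$.
\end{theorem}

\subsection{Discussion}
The closest earlier work beyond \cite{GJ,Jal} is by Cipolloni, Erd\H os and Kolupaiev \cite{CEK}. For macroscopic domains in the bulk they bound the variance of the number of eigenvalues by $n^{1-1/40+\epsilon}$ in the complex case and by $n^{1-1/106+\epsilon}$ in the real case. They leave the expected order $\sqrt n$ open. Lachi\`eze-Rey \cite{LR} obtained the perimeter order after averaging over centers, for balls of radius less than $n^{1/8}$ eigenvalue spacings. Theorem \ref{thm:count} gives the variance bound $n^\epsilon(1+\sqrt n\abs{\partial\Omega})$ on every scale, without averaging and including the edge. In the real case this applies to balls and to boundaries that cross the real axis transversally.

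The exponent $3/4$ in the expansion of $D_n$ cannot be improved, because the number of Ginibre eigenvalues in $B_1(0)$ fluctuates on the scale $n^{1/4}$ \cite{Rid}. The lower bound on $D_n^\circ$ is a consequence of Beck's theorem \cite{Beck} and holds for every configuration of points.

One case remains open. For real matrices we do not prove $D_n\sim(2\pi n)^{-1/2}$ with unrestricted radii, and there we do not improve the bound of \cite{GJ}. Very large balls can follow the real axis, which for real Gaussian entries carries about $\sqrt{2n/\pi}$ eigenvalues \cite{EKS}. For such balls $\bar\mu_n$ is no longer the correct centering. We also make no attempt to remove the factors $n^\epsilon$ from the error terms, or to optimize the exponent $1/300$.

The proof interpolates between $A$ and the Ginibre ensemble inside $\Lambda_\sigma$, which solves the heat equation. We use the cumulant expansion \cite{KKP} in the high moment form of \cite{HK,LS}. The formula for $\Lambda_\sigma$ in Lemma \ref{lem:formula} rests on the determinantal structure of the Laguerre process \cite{KO}, and is related to the contour integrals for its kernel in \cite{DF}. The cancellation along $\partial\Omega$ comes from the near orthogonality of singular vectors of $A-z$ for different $z$, an idea introduced in \cite{CES}.

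\section{Proofs of the Smoothing Estimates}\label{sec:smooth}

Put $P(s)=\det(YY^*+s)$ and $h(s)=\log P(s)-s/\sigma$. Let $R_s,\tilde R_s$ be $R,\tilde R$ with $c$ replaced by $s\in\IC$, and define
\[
K_s=R_sY=Y\tilde R_s,\qquad (K_s')_{ij}=\overline{(K_{\bar s})_{ij}},\qquad (T_s)_{ij}=s(R_s)_{ii}(\tilde R_s)_{jj}.
\]
Adding $y$ to $Y_{ij}$ multiplies $P(s)$ by $(1+\bar yK_{ij})(1+yK'_{ij})+\abs y^2T_{ij}$. Hence $\cD^m_{ij}h$ is a homogeneous polynomial of degree $m$ in $K_{ij},K'_{ij},T_{ij}$, where $T$ has degree two. In particular
\begin{equation}\label{eq:basic}
\bar\nabla h=K_s,\qquad\bar\partial_{ij}^2h=-(K_s)_{ij}^2,\qquad\sum_{i,j}\partial_{ij}\bar\partial_{ij}h=s(\tr R_s)^2 .
\end{equation}

\begin{lemma}\label{lem:formula}
Let $c>0$, and let $\mathcal C$ consist of the two rays $c+e^{\pm2\pi\ii/3}[0,\infty)$, oriented upwards. If the $w_k$ are positive and distinct, then
\begin{equation}\label{eq:formula}
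\Lambda_\sigma(Y)=h(c)+\int_0^\infty\Big(\int_{\mathcal C}\frac{e^{h(r)-h(s)}}{(r-s)^2}\,\frac{ds}{2\pi\ii}\Big)dr .
\end{equation}
\end{lemma}

\begin{proof}
By \cite{KO}, the squared singular values of $Y+\sqrt\sigma\mathcal G$ have a joint density proportional to $\prod_{k<l}(x_l-x_k)\det[\mathsf k_\sigma(w_k,x_l)]$. Here $\mathsf k_\sigma$ is the transition density of $\mathcal A=\partial_xx\partial_x$, and $\mathsf k_\sigma(w,0)=\sigma^{-1}e^{-w/\sigma}$. Let $l_k$ be the Lagrange polynomials for the nodes $w_k$. The polynomials $e^{-\sigma\mathcal A}l_k$ are biorthogonal to the functions $\mathsf k_\sigma(w_l,\cdot)$, so the one-point density is $\sum_k\mathsf k_\sigma(w_k,x)(e^{-\sigma\mathcal A}l_k)(x)$. Checking on monomials gives $(e^{-\sigma\mathcal A}l)(0)=\sigma^{-1}\int_0^\infty e^{-r/\sigma}l(-r)dr$ for every polynomial $l$. The density at $0$ is therefore
\[
\sum_k\int_0^\infty\sigma^{-2}e^{-(r+w_k)/\sigma}\frac{P(r)}{(r+w_k)P'(-w_k)}\,dr .
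\]
This equals $\partial_\sigma\Lambda_\sigma$. Indeed, by the heat equation and \eqref{eq:basic}, the $\sigma$-derivative of $\IE\sum_k\log(x_k+s)$ is $\IE\, s(\sum_k(x_k+s)^{-1})^2$. As $s\downarrow0$, the diagonal terms tend to the density at $0$. The others are $\mathcal O(s\log^2s)$, since the two-point density is bounded. Integrating in $\sigma$, we get
\[
\Lambda_\sigma(Y)-h(0)=\sum_k\int_0^\infty\frac{e^{-(r+w_k)/\sigma}P(r)}{(r+w_k)^2P'(-w_k)}\,dr .
\]
The integrands are the residues of the inner integral in \eqref{eq:formula} at $s=-w_k$. For $r<c$ there is one more pole to the left of $\mathcal C$, at $s=r$. Its residue $-h'(r)$ integrates to $h(0)-h(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Since \eqref{eq:formula} holds for every $c$, we may freeze $c$ while differentiating. Put
\[
b^2=c^{-2}+\tr R^2,\qquad q(s)=\frac{(c+\abs s)^2}{c\,\dist(s,(-\infty,0])}.
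\]
Then $\abs{w_k+s}^{-1}\lesssim qg_k^{-2}$ and $\abs s\le qc$. We write $\lesssim_q$ for bounds up to a constant times a fixed power of $q$. Since $b\ge1/c$, Cauchy's estimate shows that such bounds survive an application of $b^{-1}\partial_s$.

\emph{Step 1: the factors.} The spectral decomposition and $\sqrt cR\le R^{1/2}$ give
\begin{equation}\label{eq:f1}
\norm K_\infty\lesssim_q\rho,\quad\norm T_\infty\lesssim_q\rho^2,\quad\norm K_2\lesssim_q\sqrt{n\omega},\quad\norm T_2\lesssim_q n\rho\omega\sqrt c .
\end{equation}
Call $\delta\in\{\vartheta^{-1/2}\partial_z,\ \vartheta^{-1/2}\bar\partial_z,\ b^{-1}\partial_s\}$ a \emph{variation}. We claim that
\begin{gather}
\norm{\delta K}_R\lesssim_q1,\qquad\norm{\delta K}_2\lesssim_qc^{-1/2}\le\sqrt{n\omega},\qquad\norm{\delta T}_2\lesssim_q\rho\sqrt{n\omega},\label{eq:f2}\\
\norm{\partial_z\bar\partial_zK}_R+\abs{\partial_z\bar\partial_zh}\lesssim_q\vartheta,\qquad\abs{b^{-1}\partial_s\partial_zh}\lesssim_q\sqrt\vartheta .\label{eq:f3}
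\end{gather}
The bounds for $K'$ and for $\bar\partial_z$ in place of $\partial_z$ follow by conjugation. Put $F_{kl}=u_k^*v_l$ and note that
\begin{equation}\label{eq:tau}
c\,\norm{R^{1/2}\tilde R^{1/2}}_2^2=c\tr R\tilde R\le2\vartheta .
\end{equation}
We have $\partial_zK_s=-sR_s\tilde R_s$ and $\bar\partial_zK_s=K_s^2$. Their entries in the singular bases, multiplied by $\min(g_k,g_l)$, are $\lesssim_q(\abs{F_{kl}}+\abs{F_{lk}})/\max(g_k,g_l)$. The matrix $\partial_sK_s=-R_s^2Y$ is diagonal in these bases, with entries $\lesssim_qg_k^{-3}$. This proves the bound on $\norm{\delta K}_R$, and $\norm\cdot_2\le c^{-1/2}\norm\cdot_R$ gives the next one. Further,
\[
\partial_z\bar\partial_zK_s=-s(K_sR_s\tilde R_s+R_s\tilde R_sK_s),\quad\partial_z\bar\partial_zh=s\tr R_s\tilde R_s,\quad\partial_s\partial_zh=\tr Y^*R_s^2 .
\]
By \eqref{eq:tau} and $\norm{K_s\tilde R^{-1/2}}\lesssim q$ we get $\norm{sK_sR_s\tilde R_s\tilde R^{-1/2}}_2\lesssim_q\vartheta$, and symmetrically for the second summand. Also $\abs{\tr Y^*R_s^2}\lesssim_q\sum_k\abs{F_{kk}}g_k^{-3}\lesssim b\sqrt\vartheta$. This proves \eqref{eq:f3}.

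It remains to bound $\delta T$. From $\partial_zR_s=R_s\tilde R_sY^*$, Cauchy--Schwarz and \eqref{eq:tau},
\[
c\sum_i\abs{\partial_z(R_s)_{ii}}^2\lesssim_q\omega\vartheta,\qquad
c\sum_i\abs{\partial_s(R_s)_{ii}}^2\lesssim_q\omega b^2,\qquad c\sum_j\tilde R_{jj}^2\le n\rho^2 ,
\]
and the same holds with $R$ and $\tilde R$ exchanged. This covers all terms except $(R_s)_{ii}(\tilde R_s)_{jj}$ in $\partial_sT$. H\"older's inequality gives $R_{ii}^3\le\rho^2(R^2)_{ii}$, so
\[
\sum_{i,j}R_{ii}^2\tilde R_{jj}^2\le\omega\sum_{i,j}(R_{ii}^3+\tilde R_{jj}^3)\le2n\omega\rho^2b^2 .
\]

\emph{Step 2: products.} Let $\cD$ be one of the differential operators in (a)--(d), and let $\Theta$ be the bound claimed for it. By the chain rule, $\cD e^{h(r)-h(s)}$ is $e^{h(r)-h(s)}$ times a sum of products of brackets $\cD'h(r)-\cD'h(s)$. Write each bracket as the integral of $\partial_s\cD'h$ along the two segments from $s$ through $c$ to $r$. Each bracket then yields a factor
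\[
x=b(\abs{r-c}+\abs{s-c})
\]
and an operator $b^{-1}\partial_s$, which we may use as a variation or discard by Cauchy's estimate. On the segments, $q$ is bounded by a constant times a power of $q(r)+q(s)$.

For (a) we now use \eqref{eq:f1}, and for (b) we use \eqref{eq:f2} and \eqref{eq:f3}. In (c) and (d), the derivative $\partial_z$ either acts on a factor $K,K',T$ or forms a bracket of its own. In the latter case we bound this bracket by \eqref{eq:f3} and keep $b^{-1}\partial_s$ in another one. Either way we obtain $\sqrt\vartheta$ times a monomial of degree $m$ in which exactly one factor carries a variation. Its $\ell^2$ norm is $\lesssim_q\rho^{m-1}\sqrt{n\omega}$. For $m=3$ the entrywise products are of the types $\delta K\,K\,K$, $\delta T\,K$ and $\delta K\,T$, and each has $\ell^1$ norm $\lesssim_qn\omega\rho$ by Cauchy--Schwarz. In (d) only $\delta K\,K$ occurs, and the definition of $\beta$ applies. Thus, in the relevant seminorm,
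\begin{equation}\label{eq:prod}
\norm{\cD h(c)}\lesssim\Theta,\qquad\norm{\cD e^{h(r)-h(s)}}\lesssim\Theta\,x(1+x)^C(q(r)+q(s))^C\abs{e^{h(r)-h(s)}}.
\end{equation}

\emph{Step 3: integration.} Put $a_0=1/c$ and $a_k=g_k^{-2}$. Then $\sum a_k=1/\sigma$, $\sum a_k^2=b^2$ and
\[
e^{h(c+y)-h(c)}=e^{-a_0y}\prod_{k\ge1}(1+a_ky)e^{-a_ky}.
\]
There are absolute constants $c_0,\epsilon_0>0$ such that $\abs{(1+y)e^{-y}}\le\exp(-c_0\abs y^2/(1+\abs y))$ in two cases: for real $y\ge-1$, and for $y=\lambda y'$ with $0\le\lambda\le1$ and $y'$ within $\epsilon_0$ of $[-1,-1/2]$. The reciprocal obeys the same bound when $\arg y=\pm2\pi/3$. The factor containing $a_0$ obeys these bounds up to a constant. Since $a_k\le b$, we obtain
\[
\abs{e^{h(r)-h(s)}}\lesssim e^{-c_0x}
\]
for $s\in\mathcal C$, whenever $r\ge0$ or $r$ is within $\epsilon_0c$ of $[0,c/2]$.

For $s\in\mathcal C$ and $r\ge c/2$ we have $q\lesssim1+x$. So the second bound in \eqref{eq:prod} is $\lesssim\Theta xe^{-c_1x}$ with $c_1>0$. The same holds for $0\le r\le c/2$. Indeed, $\cD e^{h(r)-h(s)}$ is entire in $r$, so the logarithm of its seminorm is subharmonic. We average over the circle of radius $\epsilon_0c$ around $r$, on which $x$ changes by a bounded factor and $\log q$ has bounded mean.

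Finally $\abs{r-s}\gtrsim x/b$ for $r\ge0$ and $s\in\mathcal C$. Hence the differentiated double integral converges absolutely and is $\lesssim\Theta$. The convergence is locally uniform in $Y$. This justifies the differentiation and extends the result to all $Y$ by continuity.
\end{proof}

The smoothing is removed by the following inequality.

\begin{lemma}\label{lem:remove}
We have $0\le\Lambda_\sigma(Y)-\log\abs{\det Y}^2\le\sigma(\tr R_\sigma^{1/2})^2\big(1+\log(1+\sigma/w_1)\big)$.
\end{lemma}

\begin{proof}
The lower bound is plurisubharmonicity. For the upper bound let $Y$ be diagonal, and apply $\log\abs{\det M}^2\le\norm M_2^2-n$ to $M=R_\sigma^{1/4}(Y+\sqrt\sigma\mathcal G)R_\sigma^{1/4}$. This gives
\[
\Lambda_\sigma(Y)\le\log P(\sigma)-\sigma\tr R_\sigma+\sigma(\tr R_\sigma^{1/2})^2 .
\]
Now use $\log(1+y)-\frac y{1+y}\le\frac y{1+y}\log(1+y)$ with $y=\sigma/w_k$, and $\tr R_\sigma\le(\tr R_\sigma^{1/2})^2$.
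\end{proof}

\section{Proofs of the Rates of Convergence}\label{sec:rates}

Put $\sigma_0=n^{-5/2}$. For $Y=A-z$ we write $R(z,c)$, $\rho(z,c)$ and so on. Note that $\rho$ and $\vartheta$ decrease in $c$. Decorrelation is measured by two functions $\gamma$ and $\gamma_*$.
\begin{itemize}
\item Under (I) let $\gamma(d)=(1+\sqrt n\min(d,1))^{-1}$. Let $\gamma_*(z)=\gamma(\abs{\Im z})$ in the real case and $\gamma_*=0$ in the complex case.
\item Under (A) let $\gamma(d)=1$ for $d<n^{-1/144}$ and $\gamma(d)=n^{-1/100}$ otherwise. Let $\gamma_*(z)=\gamma(\dist(z,\mathcal L))$, where $\mathcal L$ is a deterministic line through $0$ specified in the appendix. If \eqref{eq:nonreal} holds, let $\gamma_*=n^{-1/100}$ instead.
\end{itemize}

\begin{lemma}\label{lem:apriori}
The following bounds hold simultaneously for $\abs z,\abs{z'}\le50$ and $c,c'\ge\sigma_0$, where $R=R(z,c)$ and $R'=R(z',c')$.
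\begin{enumerate}[(i)]
\item $R_{ii}+\tilde R_{ii}\prec n^{-1}\tr R\prec c^{-1/2}+(nc)^{-1}$ and $\rho\prec n^{-1}\tr R^{1/2}\prec1+(n\sqrt c)^{-1}$. The bound $\rho\prec n^{1/4}$ persists if one entry of $A$ is changed by at most $n^{-1/3}$.
\item $\int_B\vartheta(z,\sigma_0)dz\prec1$ for balls $B$ of radius $\mathcal O(n^{-1/2})$.
\item $\norm{R^{1/2}R'^{1/2}}+\norm{\tilde R^{1/2}\tilde R'^{1/2}}\prec\gamma(\abs{z-z'})(\tr R\,\tr R')^{1/2}$ and $\beta\prec\gamma_*(z)\tr R$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. If $R_k=R(\zeta_k,c_k)$ and $\max_k\sum_l\gamma(\abs{\zeta_k-\zeta_l})\le\Gamma$, then \eqref{eq:split} and (iii) give, for any matrices $M_k$,
\begin{equation}\label{eq:orth}
\Big\lVert\sum_kM_k\Big\rVert_2^2\prec\Gamma\sum_k\norm{M_k}_{R_k}^2\tr R_k .
\end{equation}

We use the cumulant expansion in the following form. Let $\phi(A)$ be smooth, with each derivative bounded by a power of $n$. Suppose that $\cD_{ij}^m\phi\prec n^{C+m/4}$ for all $m$, also after changing $A_{ij}$ by at most $n^{-1/3}$. Taylor's formula shows that for every $Q$ there is $m_0$ with
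\begin{equation}\label{eq:cum}
\IE\,\bar A_{ij}\phi=\frac1n\IE(\partial_{ij}+\bar\theta_{ij}\bar\partial_{ij})\phi+\mathcal O\Big(\sum_{m=2}^{m_0}n^{-\frac{m+1}2}\,\IE\abs{\cD^m_{ij}\phi}+n^{-Q}\Big).
\end{equation}
In our applications these hypotheses follow from Lemma \ref{lem:apriori}(i) together with Theorem \ref{thm:smooth}(a) or \eqref{eq:f1}. All variables are polynomially bounded, so $\prec$ may be used under expectations.

\subsection{Small singular values}
The first step shows that few points of a curve have a singular value far below $1/n$.

\begin{lemma}\label{lem:wegner}
Let $\zeta_1,\dots,\zeta_J\in B_{50}(0)$ be deterministic, with $J\lesssim\sqrt n$ and $\max_k\sum_l\gamma(\abs{\zeta_k-\zeta_l})\le\Gamma$. Put $W=\Gamma+\sum_k\gamma_*(\zeta_k)^2$. Then $\sum_k\rho(\zeta_k,\sigma_0)^2\prec\sqrt n\,W$.
\end{lemma}

\begin{proof}
Let $R_k$ and $\rho_k$ refer to $(\zeta_k,\sigma_0)$. Put
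\[
\xi_k=\sigma_0\tr R_k\prec1,\qquad Z=1+\sum_k\xi_k\prec\sqrt n .
\]
By Lemma \ref{lem:apriori}(i), $\mathcal O_\prec(1)$ singular values of $A-\zeta_k$ lie below $1/n$, and the others contribute $\mathcal O_\prec(1)$ to $n^{-1}\tr R_k^{1/2}$. By Cauchy--Schwarz, $\rho_k^2\prec1+\sqrt n\,\xi_k$. So $\sum\rho_k^2\prec\sqrt nZ$, and it suffices to prove $Z\prec W$.

Let $\sigma_1=n^{-2}$. The number of $w_l\le\sigma$ is an integer, hence at most its own square, which is at most $4(\sigma\tr R_\sigma)^2$. Summing over dyadic $\sigma\in[\sigma_0,\sigma_1]$ and using \eqref{eq:basic}, we obtain
\begin{equation}\label{eq:Z}
Z\lesssim\sum_\sigma\sigma_0\sum_{i,j}\partial_{ij}\bar\partial_{ij}\Phi_\sigma+\mathcal O_\prec(1),\qquad\Phi_\sigma=\sum_k\log\frac{P_k(\sigma)}{P_k(\sigma_1)},
\end{equation}
where $P_k$ belongs to $Y=A-\zeta_k$. Here we used $\sigma_0\sigma_1(\tr R_{\sigma_1})^2+\sigma_0\tr R_{\sigma_1}\prec n^{-1/2}$.

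Fix $\sigma$ and an integer $p\ge2$, and write $\Phi=\Phi_\sigma$. Apply \eqref{eq:cum} to $\phi=Z^{p-1}\bar\partial_{ij}\Phi$, multiply by $n\sigma_0$ and sum over $i,j$. One term is $\IE Z^{p-1}\sigma_0\sum\partial_{ij}\bar\partial_{ij}\Phi$. We bound all the others.

For the left side of \eqref{eq:cum} we have
\[
n\sigma_0\Big|\sum_{i,j}\bar A_{ij}\bar\partial_{ij}\Phi\Big|\lesssim n\sigma_0\norm A\sum_k\tr R_k^{1/2}\prec n^{-1/2}\sum_k\rho_k\prec\sqrt Z .
\]
The $k$th summands of $\bar\nabla\Phi$ and $\bar\nabla Z$ are $K_\sigma-K_{\sigma_1}$ and $-\sigma_0R_k^2Y$. Both have squared $\norm\cdot_{R_k}$-norm at most $\sigma_1\tr R_{\sigma_1}\prec1$. So \eqref{eq:orth} gives $\sigma_0\norm{\bar\nabla\Phi}_2\norm{\bar\nabla Z}_2\prec\Gamma Z$. Factoring $(K_\sigma)_{ij}^2-(K_{\sigma_1})_{ij}^2$ and using the bound on $\beta$, we get
\[
\sigma_0\Big|\sum_{i,j}\bar\theta_{ij}\bar\partial_{ij}^2\Phi\Big|\prec\sum_k\gamma_*(\zeta_k)\xi_k\prec\sqrt{WZ}.
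\]

For the higher terms, $\abs{\cD^m_{ij}\Phi}\lesssim\sum\rho_k^m$. Moreover $\abs{\cD_{ij}^m\xi_k}\lesssim\xi_k\rho_k^m$, because $\xi_k=\sigma_0\partial_s\log P_k(\sigma_0)$, and applying $\sigma_0\partial_s$ to $K$ or $T$ gains the factor $\sigma_0\norm{R_k}\le\xi_k$ over \eqref{eq:f1}. Therefore
\[
n^{-1/2}\norm{\cD^1\Phi}_\infty\prec\sqrt Z,\qquad n^{-m/2}\norm{\cD^m\Phi}_\infty\prec n^{-m/4}Z\quad(m\ge2),
\]
and $n^{-m/2}\norm{\cD^mZ}_\infty\prec n^{-m/4}Z$ for all $m\ge1$. Each higher term contains at least three derivatives and has the prefactor $n^3\sigma_0=\sqrt n$. It is thus $\prec Z^{p-1/2}+n^{-1/4}Z^p\prec Z^{p-1/2}$.

Together with \eqref{eq:Z} this gives $\IE Z^p\le n^\epsilon\,\IE(WZ^{p-1}+\sqrt WZ^{p-1/2})$ for every $\epsilon>0$. H\"older's and Markov's inequalities yield $Z\prec W$.
\end{proof}

\subsection{Comparison with the Ginibre ensemble}
Let $\Omega$ be regular and let $z_1,\dots,z_J$ be a maximal $n^{-1/2}$-separated subset of $\partial\Omega$. Then $J\lesssim1+\sqrt n\abs{\partial\Omega}\lesssim\sqrt n$, and a ball of radius $r$ contains $\mathcal O(1+r\sqrt n)$ of these points. Put $Q_k=B_{10/\sqrt n}(z_k)$ and
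\[
\gamma_k=\sup_{Q_k}\gamma_*,\qquad\Gamma=\max_k\sum_l\gamma(\dist(Q_k,Q_l)),\qquad L=\sqrt{J\Gamma}+\sum_k\gamma_k^{2/3}.
\]

\begin{proposition}\label{prop:main}
Under (A) or (I) we have $n\abs{\mu_n(\Omega)-\bar\mu_n(\Omega)}\prec L$.
\end{proposition}

\begin{proof}
\emph{Step 1: test functions.} Choose powers of two $\delta_k\le1$ with $\delta_k\asymp\sqrt{\Gamma/J}+\gamma_k^{2/3}$. Let $S_k$ be the set of points of $Q_k$ within $\delta_k/\sqrt n$ of $\partial\Omega$, so that $\abs{S_k}\lesssim\delta_k/n$. Take a partition of unity $\chi_0,\dots,\chi_J$, smooth on the scale $n^{-1/2}$, such that $\chi_k$ is supported in $Q_k$ for $k\ge1$ and $\chi_0$ vanishes within $4/\sqrt n$ of $\partial\Omega$. Let $0\le f_k^-\le\eins_\Omega\le f_k^+\le1$ be smooth on the scale $\delta_k/\sqrt n$ and equal to $\eins_\Omega$ beyond that distance from $\partial\Omega$. The functions
\[
f^\pm=\chi_0\eins_\Omega+\sum_{k\ge1}\chi_kf_k^\pm
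\]
enclose $\eins_\Omega$, and $n\int\abs{f^\pm-\eins_\Omega}\lesssim\sum\delta_k\lesssim L$. The density of $\bar\mu_n$ is at most $1/\pi$. So it suffices to prove $n\abs{\int f\,d(\mu_n-\bar\mu_n)}\prec L$ for $f=f^\pm$. We have
\[
\abs{\Delta f}+\abs{\nabla f}^2\lesssim\psi:=\sum_kn\delta_k^{-2}\eins_{S_k},\qquad\int\psi\lesssim J^{3/2}\lesssim\sqrt nL .
\]

Fix $\alpha\in[1/10,1]$ and a dyadic $\delta$. Apply Lemma \ref{lem:wegner} to the points $\zeta_k/\alpha$, where $k$ runs over the indices with $\delta_k=\delta$, and average over $\zeta_k\in S_k$. Since $\delta^{-1}(\Gamma+\sum_{\delta_k=\delta}\gamma_k^2)\lesssim L$, summing over $\delta$ gives
\begin{equation}\label{eq:weighted}
\int\psi(z)\rho(z/\alpha,\sigma_0)^2dz\prec\sqrt nL .
\end{equation}

\emph{Step 2: the interpolation and its endpoints.} Let $t_0=n\sigma_0=n^{-3/2}$. For $t_0\le t\le1+t_0$ put $\alpha=\sqrt{1+t_0-t}$ and
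\[
N_t(Y)=\frac1{4\pi}\int\Delta f(z)\,\Lambda_{t/n}(Y-z)\,dz,\qquad F_t=N_t(\alpha A).
\]
Thus $N_t(Y)$ is the expected sum of $f$ over the eigenvalues of $Y+\sqrt{t/n}\,\mathcal G$. In particular $F_*:=F_{1+t_0}$ is deterministic, and $F_*=n\int f\,d\bar\mu_n+\mathcal O(1)$ because $\int\abs{\nabla f}\lesssim1$. At the other end, Lemma \ref{lem:remove} and \eqref{eq:weighted} give
\[
\Big|F_{t_0}-n\int f\,d\mu_n\Big|\lesssim n^{-1/2}\int\psi\,\rho(z,\sigma_0)^2\log\Big(2+\frac{\sigma_0}{w_1(z)}\Big)dz\prec L .
\]
The logarithm is harmless here. By Proposition \ref{prop:LL} and Fubini's theorem, w.o.p.\ it exceeds $n^\epsilon$ only on a set of measure at most $n^{-Q}$. Its $L^2$ norm is polynomially bounded, since $w_1\ge\abs{\det(A-z)}^2\norm{A-z}^{2-2n}$. It remains to prove $F_{t_0}-F_*\prec L$.

\emph{Step 3: derivatives.} We apply Theorem \ref{thm:smooth} to $Y=\alpha A-z$ and $\sigma=t/n$, with its own $c=c(z)$. By the choice of $c$ we have $c\ge t/n$ and $\tr R\le n/t$. Put $\rho_t=1+(nt)^{-1/2}\lesssim n^{1/4}$. We claim that
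\begin{equation}\label{eq:scaled}
\omega\prec\frac1t,\qquad\rho\prec\rho_t,\qquad\int\psi\rho^2\prec\sqrt nL,\qquad\int_{Q_k}\vartheta\prec1,
\end{equation}
and that Lemma \ref{lem:apriori}(iii) holds for $Y$. For $\alpha\ge1/10$ this follows by scaling from Lemma \ref{lem:apriori} and \eqref{eq:weighted}, because $\gamma$ and $\gamma_*$ do not increase under $z\mapsto z/\alpha$. For $\alpha<1/10$, the bound $\tr R\le n/t$ gives $g_n\ge\sqrt t$. Hence $g_1\ge\sqrt t-2\alpha\norm A\ge1/3$, also after changing one entry as in Lemma \ref{lem:apriori}(i). Then $R\asymp1$ and all claims are immediate.

We now show that, at the matrix $\alpha A$,
\begin{align}
n^{-m/2}\norm{\cD^mN_t}_\infty&\prec L,& n^{-m/2}\norm{\cD^mN_t}_2&\prec L/\sqrt t\quad(m\ge1),\label{eq:N1}\\
\frac1n\Big|\sum_{i,j}\bar\theta_{ij}\bar\partial_{ij}^2N_t\Big|&\prec L/t,& n^{-m/2}\norm{\cD^mN_t}_1&\prec L/t\quad(m\ge3).\label{eq:N2}
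\end{align}
By (a), the first quantity is $\prec n^{-1/2}\int\psi\rho\prec n^{-1/4}J^{3/4}\sqrt L\lesssim L$.

The $\ell^2$ bound for $m=1$ is where the cancellation takes place. Let $f^0$ be constructed like $f$, but with all $\delta_k=1$. Then
\[
\pi\bar\nabla N_t=\int(f-f^0)\,\partial_z\bar\partial_z\bar\nabla\Lambda-\int\bar\partial_zf^0\;\partial_z\bar\nabla\Lambda .
\]
The integrands are supported in $\bigcup Q_k$, and by (b) they have $\norm\cdot_R$-norm $\lesssim n+\vartheta$. The integral of this over each $Q_k$ is $\prec1$. The integrated form of \eqref{eq:orth} therefore gives $\norm{\bar\nabla N_t}_2^2\prec\Gamma Jn/t\le nL^2/t$.

In the remaining bounds we integrate by parts once. By \eqref{eq:scaled},
\[
\int\abs{\nabla f}\sqrt\vartheta\,\rho\lesssim\Big(\sum_k\int_{Q_k}\vartheta\Big)^{1/2}\Big(\int\psi\rho^2\Big)^{1/2}\prec\sqrt{nL}.
\]
So (c) gives, for $m\ge2$,
\[
n^{-m/2}\norm{\cD^mN_t}_2\prec(\rho_t/\sqrt n)^{m-2}\sqrt{L/t},\qquad n^{-3/2}\norm{\cD^3N_t}_1\prec\sqrt L/t .
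\]
For $m\ge4$ we use $\norm\cdot_1\le n\norm\cdot_2$ and $\rho_t^2\sqrt t\lesssim1$. Finally, (d) bounds the first quantity in \eqref{eq:N2} by
\[
\frac1t\sum_k\gamma_k\frac{\sqrt n}{\delta_k}\int_{S_k}\sqrt\vartheta\prec\frac1t\sum_k\gamma_k\delta_k^{-1/2}\lesssim\frac Lt .
\]

\emph{Step 4: moments.} Let $p$ be even and $\Psi(t)=\IE(F_t-F_*)^p$. By the heat equation,
\[
\frac{d}{dt}F_t=\frac1n\sum_{i,j}\partial_{ij}\bar\partial_{ij}N_t-\frac1\alpha\Re\sum_{i,j}\bar A_{ij}\bar\partial_{ij}N_t .
\]
Apply \eqref{eq:cum} to $\phi=(F_t-F_*)^{p-1}\bar\partial_{ij}N_t$. Each derivative in $A_{ij}$ produces a factor $\alpha$, so the two Laplacians cancel. Every remaining term of $\Psi'$ is a sum over $i,j$ of a product of $l\ge1$ factors $n^{-m/2}\cD_{ij}^mN_t$, multiplied by $(F_t-F_*)^{p-l}$. For $l=1$ the sum is bounded by \eqref{eq:N2}. For $l\ge2$ we bound two factors in $\ell^2$ and the rest in $\ell^\infty$, using \eqref{eq:N1}. In all cases the sum is $\prec L^l/t$. Consequently
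\[
\abs{\Psi'(t)}\le\frac{n^\epsilon L}t\,(\Psi(t)+L^p)^{1-1/p}.
\]
Since $\Psi(1+t_0)=0$, integration gives $\Psi(t_0)^{1/p}\lesssim n^\epsilon L\log n$. As $p$ and $\epsilon$ are arbitrary, $F_{t_0}-F_*\prec L$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Under (I) we have $\Gamma\lesssim\log n$, and $\sum\gamma_k^{2/3}$ is bounded by a constant times one plus the additional term in the statement. So Proposition \ref{prop:main} applies. A ball can be replaced by its intersection with $B_4(0)$, because $\norm A\le3$ w.o.p.\ and $\bar\mu_n(\IC\setminus B_3(0))$ is exponentially small. On a circle of radius $r$, the points within distance $y$ of a given line have total length $\mathcal O(\sqrt{ry})$. A dyadic decomposition in $y$ bounds the additional term by $\mathcal O(1+(r\sqrt n)^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rate} and \ref{thm:rateA}]
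Inside $B_4(0)$, every ball or quadrant lies between two sets from a fixed family of polynomially many sets of the same kind, whose areas differ by $\mathcal O(1/n)$. By a union bound, Proposition \ref{prop:main} therefore holds simultaneously for all of them.

Under (I), this bounds $\abs{\mu_n-\bar\mu_n}$ by $\mathcal O_\prec(n^{-3/4})$ on all balls and quadrants in the complex case. In the real case the bound is $\mathcal O_\prec(\sqrt r\,n^{-3/4})$ on balls of radius at most $r$. Under (A) we have $\Gamma\lesssim n^{1/2-1/144}$. For balls of bounded radius, the length estimate above gives $\sum\gamma_k^{2/3}\lesssim n^{1/2-1/288}$. Under \eqref{eq:nonreal} this holds for all balls. Hence $L\lesssim n^{1/2-1/288}$. The expansions of $D_n$ and $D_n^r$, and the upper bounds on $D_n^\circ$, now follow from \eqref{eq:gin} and the sentence after it.

For $d_n$, recall that the density of $\bar\mu_n$ at $z$ is $1/\pi$ times the probability that a Poisson variable with mean $n\abs z^2$ is less than $n$. So $\bar\mu_n-\mu_\infty$ is radial, has total mass zero, and has density $\mathcal O(e^{-c_0n(\abs z-1)^2})$. The angle that a quadrant cuts out of the circle $\abs z=r$ differs from its value at $r=1$ by $\mathcal O(\abs{r-1}^{1/2})$. Hence $\bar\mu_n-\mu_\infty$ is $\mathcal O(n^{-3/4})$ on quadrants.

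For the lower bound put $E=nD_n^\circ$, and note that no eigenvalue in $B_{1-\tau}(0)$ has multiplicity above $E$. Rotate a square of fixed size inside $B_{1-\tau}(0)$ about a generic center. Its boundary meets at most one distinct eigenvalue at a time, and the average of its indicator function is an average of indicator functions of balls. So in some position the number $N$ of eigenvalues in the square is within $E$ of $n$ times its $\mu_\infty$-measure. By Beck's theorem \cite{Beck}, for any $N$ points in a square there is a ball contained in the square whose count differs from the proportional share of $N$ by $\gtrsim N^{1/4-\epsilon}$. This difference is at most $2E$. Thus $E\gtrsim n^{1/4-\epsilon}$ for every $\epsilon>0$.
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{lem:apriori}. All resolvent quantities are Lipschitz in the parameters with polynomial constants, so a net argument makes the estimates simultaneous. If $c\ge\tau_0^2$ or $\abs z\ge1+\tau_0$, then all eigenvalues of $R$ are comparable and the claims involving $R$ are immediate. We exclude this case. Recall that for $c=\eta^2$ the diagonal blocks of $\Im G$ are $\eta R$ and $\eta\tilde R$, and $\abs G$ has the diagonal blocks $R^{1/2}$ and $\tilde R^{1/2}$.

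\begin{proof}[Proof of (i), (ii), and of (iii) under (I)]
Fix $\epsilon>0$ and let $c_*=\eta_*^2$, where $n\eta_*\sv=n^\epsilon$. For $c\ge c_*$ the bounds on $R_{ii}$ and $\tr R$ follow from Proposition \ref{prop:LL}. For $c<c_*$ we have $R(c)\le(1+c_*\tr R(c))R(c_*)$ and $c_*\tr R(c_*)\asymp n^\epsilon$. Hence
\begin{equation}\label{eq:dom}
c\tr R(c)\lesssim n^\epsilon,\qquad\frac{R(c)}{\tr R(c)}\lesssim n^\epsilon\frac{R(c_*)}{\tr R(c_*)},
\end{equation}
and likewise for $\tilde R$. This extends the bounds to all $c$. It also extends $\abs{\av G-\ii\sv}\prec(n\eta)^{-1}$ to $\eta<\eta_*$. The bounds on $\rho$ follow from $R(c)^{1/2}=\frac2\pi\int_0^\infty R(c+y^2)dy$. For $\eta\ge\sqrt{\sigma_0}$ all entries of $G$ are at most $\rho(z,\sigma_0)\prec n^{1/4}$. By the resolvent expansion, this bound at most doubles when one entry changes by $n^{-1/3}$. The same integral then bounds the new $\rho$.

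For (ii), comparing term by term gives $\vartheta(z,\sigma_0)\lesssim n+\sum_cc\tr R\tilde R$, with $c\in[\sigma_0,\tau_0^2]$ dyadic. Here $c\tr R\tilde R=\partial_z\bar\partial_z\log P(c)\ge0$. The function $U(z,\eta)=\log(\abs z^2+(\eta+\sv)^2)-\sv^2$ satisfies $\partial_\eta U=2\sv$ and $\partial U/\partial\abs z^2=\su$. Since $\su\le1$ decreases in $\abs z$, we get $\partial_z\bar\partial_zU\le1$. Integrating the averaged law in $\eta$ yields
\[
\log P(c)-\log P(\tau_0^2)=nU(z,\sqrt c)-nU(z,\tau_0)+\mathcal O_\prec(1).
\]
The two terms at $\tau_0$ have Laplacian $\mathcal O(n)$. Testing against the Laplacian of a bump function on the scale $n^{-1/2}$ proves (ii).

Under (I), Proposition \ref{prop:CEX}, \eqref{eq:dom} and the trivial bound $\tr RR'\le\tr R\,\tr R'$ give
\[
\norm{R^{1/2}R'^{1/2}}_2^2=\tr RR'\prec\gamma(\abs{z-z'})^2\tr R\,\tr R',
\]
and likewise for $\tilde R$. In the complex case $\beta=0$. In the real case $\theta_{ij}=1$ and $R(z)^T=R(\bar z)$. Any $K$ in the definition of $\beta$ has the form $R^{1/2}V=V\tilde R^{1/2}$ with $\norm V\le1$. By \eqref{eq:split},
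\[
\abs{\tr M^TK}\le\norm{R(\bar z)^{1/2}R(z)^{1/2}}_2+\norm{\tilde R(\bar z)^{1/2}\tilde R(z)^{1/2}}_2\prec\gamma_*(z)\tr R.\qedhere
\]
\end{proof}

Under (A) we need a substitute for Proposition \ref{prop:CEX}. The next lemma is a crude version of the two-resolvent argument in \cite{CES}, adapted to arbitrary $\theta_{ij}$. Put $\eta_1=n^{-2/3}$. Let $\Pi(z)$ be the spectral projection of the Hermitization of $A-z$ onto $[-\eta_1,\eta_1]$. It is block diagonal.

\begin{lemma}\label{lem:weak}
Assume (A). There is a line $\mathcal L$ through $0$ with the following property. Let $\abs z^2,\abs{z'}^2\le1+n^{-0.47}$, and let $B$ be deterministic and diagonal with $\norm B\le1$. Then
\begin{align*}
\norm{\Pi(z)B\Pi(z')}_2&\prec n^{-1/72}&&\text{if }\abs{z-z'}\ge n^{-1/144},\\
\norm{\Pi(z)B\overline{\Pi(z)}}_2&\prec n^{-1/72}&&\text{if }\dist(z,\mathcal L)\ge n^{-1/144}\text{ or \eqref{eq:nonreal} holds.}
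\end{align*}
\end{lemma}

\begin{proof}
Let $G_1,G_2$ be the resolvents at $\ii\eta_1$ of the Hermitizations of $A-z_1$ and $A'-z_2$. Here $z_1=z$, and $(A',z_2)$ is $(A,z')$ or $(\bar A,\bar z)$. By Proposition \ref{prop:LL}, $G_l=\sM_l+\mathcal O_\prec(n^{-1/6})$ entrywise. Put $\Sigma_{ij}=\IE A_{ij}\overline{A'_{ij}}$, so that $\norm\Sigma_2\le1$. For a $2n\times2n$ matrix with diagonal $(y,\tilde y)$, let $\cS[\cdot]$ be the diagonal matrix with diagonal $(\Sigma\tilde y,\Sigma^*y)$.

\emph{Stability.} On diagonals, $\sM_1\cS[\cdot]\sM_2$ acts as $\mathbf m\cS$, where
\[
\mathbf m=\begin{pmatrix}-\sv_1\sv_2&\zeta\\\bar\zeta&-\sv_1\sv_2\end{pmatrix},\qquad\zeta=z_1\bar z_2\su_1\su_2 .
\]
Both $\mathbf m$ and $\cS$ are contractions in $\ell^2$. Let $\mathbf a,\mathbf b$ be the top left and right singular vectors of $\Sigma$, and let $\omega_0$ be the phase of $\mathbf a^*\mathbf b$. Suppose that $\norm{(1-\mathbf m\cS)\mathbf y}=\epsilon$ for a unit vector $\mathbf y$. All other singular values of $\Sigma$ are at most $2^{-1/2}$, so $\mathbf y$ is within $\mathcal O(\sqrt\epsilon)$ of the span of $(\mathbf a,0)$ and $(0,\mathbf b)$. Evaluating $\Re\,\mathbf y^*\mathbf m\cS\mathbf y$ and using $\sv_l^2+\abs{z_l}^2\su_l^2=\su_l$, we find
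\[
\sqrt\epsilon\gtrsim1-\sv_1\sv_2-(\Re\zeta\omega_0)_+\ge1-\frac{\su_1+\su_2}2+\frac14\abs{\su_1\omega_0z_1-\su_2z_2}^2\gtrsim\abs{\omega_0z_1-z_2}^2 .
\]
For $A'=A$ we have $\omega_0=1$. For $A'=\bar A$ we define $\mathcal L=\{z:\omega_0z=\bar z\}$. If \eqref{eq:nonreal} holds and $A'=\bar A$, then $\norm\Sigma$ stays away from $1$. In all cases $\norm{(1-\mathbf m\cS)^{-1}}\lesssim n^{1/36}$.

Let $\mathcal E$ be the set of deterministic matrices whose four blocks are diagonal, and put $\bT=G_1BG_2$. The map $\cS$ is bounded from $\ell^2$, normalized by $n^{-1/2}$, to $\ell^\infty$. By duality, for $E'\in\mathcal E$ with $\norm{E'}\le1$ there is $E\in\mathcal E$ with $\norm E\lesssim n^{1/36}$ and
\[
F:=\av{E'\bT}=\av{E(\bT-\sM_1\cS[\bT]\sM_2)}.
\]

\emph{Iteration.} Suppose that $F\prec\Phi$ uniformly in $E'$ and $B$, for some deterministic $\Phi\ge1$. This is true for $\Phi=n$. Conjugation by $\operatorname{diag}(1,-1)$ turns $G_l$ into $-G_l^*$. Hence
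\begin{equation}\label{eq:ImIm}
\eta_1^2\norm\bT_2^2=\tr(\Im G_1B\Im G_2B^*)\prec n\Phi,\qquad\norm{\cS[\bT]}\prec\Phi .
\end{equation}
Let $H$ be the Hermitization of $A$. From $G_1=\sM_1-\sM_1(H+\ii\sv_1)G_1$ we get
\begin{align*}
\bT-\sM_1\cS[\bT]\sM_2={}&\sM_1BG_2+\sM_1\cS[\bT](G_2-\sM_2)+(\av{G_1}-\ii\sv_1)\sM_1\bT\\
&-\sM_1\big(H\bT+\av{G_1}\bT+\cS[\bT]G_2\big).
\end{align*}
We estimate the contributions to $F/\norm E$. The first line gives $\mathcal O_\prec(1+n^{-1/6}\Phi)$. For the second line, multiply by $\bar F\abs F^{2p-2}$ and expand the term containing $H$ by \eqref{eq:cum} and its conjugate.

First derivatives falling on $\bT$ cancel the last two summands. They leave remainders of size
\[
n^{-2}(\norm{G_1}_2+\norm{G_2}_2)\norm\bT_2\prec\sqrt\Phi .
\]
First derivatives falling on $F$ or $\bar F$ give $n^{-2}\norm\bT_2\cdot n^{-1}\eta_1^{-1}\norm\bT_2\prec\Phi$ times $\abs F^{2p-2}$. By the Ward identity, the entries of $\bT/n$ and their derivatives are $\prec n^{-1/3}$, and the derivatives of $F$ are $\prec n^{1/3}$. So a term with $m\ge2$ derivatives, which fall on $l\le m$ of the factors $F,\bar F$, is
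\[
\prec n^{7/6-m/2+l/3}\abs F^{2p-1-l}\le n^{5(l+1)/18}\abs F^{2p-1-l}.
\]
H\"older's inequality now yields $F\prec n^{1/36}(n^{5/18}+n^{-1/6}\Phi+\sqrt\Phi)$. After finitely many iterations we may take $\Phi=n^{11/36}$. By \eqref{eq:ImIm}, the squared norms in the lemma are $\prec n\eta_1^2\Phi=n^{-1/36}$.
\end{proof}

\begin{proof}[Proof of (iii) under (A)]
Let $\Pi,\tilde\Pi$ be the two blocks of $\Pi(z)$, and put $\kappa=\abs z^2-1$. We claim that w.o.p.\ one of the following holds:
\begin{equation}\label{eq:dich}
\norm R\lesssim n^{-1/50}\tr R,\qquad\text{or}\qquad\kappa\le n^{-0.47}\ \text{ and }\ \tr R(1-\Pi)\lesssim n^{-1/50}\tr R .
\end{equation}
The ratio $y=\sv/\eta$ solves $y(\kappa+\eta^2(1+y)^2)=1$. Hence $y\asymp(\kappa+\eta^{2/3})^{-1}$ for $\kappa\ge0$, and $\sv\asymp\abs\kappa^{1/2}+\eta^{1/3}$ for $\kappa\le0$. Define $\eta_2$ by $n\eta_2\sv=n^{1/50}$. If $c+w_1\ge\eta_2^2$, then $\tr R/\norm R\ge\eta_2^2\tr R(\eta_2^2)\gtrsim n^{1/50}$, which is the first alternative.

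This always applies if $\kappa>n^{-0.47}$. In that case $\eta_2^2\asymp n^{-0.98}\kappa$ and $0\le\kappa^{-1}-y\lesssim\eta^2\kappa^{-4}$. The improved bound in Proposition \ref{prop:LL} then gives
\[
\eta_2^2\tr\big(R(\eta_2^2)-R(4\eta_2^2)\big)\lesssim n\eta_2^4\kappa^{-4}+o(1)=o(1),
\]
whereas $w_1\le\eta_2^2$ would make the left side at least $3/10$.

In the remaining case $c<\eta_2^2$ and $\kappa\le n^{-0.47}$, so $\eta_2\lesssim n^{-0.72}$. Therefore
\[
\frac{\tr R(1-\Pi)}{\tr R}\le\frac{2\tr R(\eta_1^2)}{\tr R(\eta_2^2)}\lesssim\frac{\kappa_++\eta_2^{2/3}}{\eta_1^{2/3}}\lesssim n^{-1/50},
\]
which proves \eqref{eq:dich}.

The bounds in (iii) are trivial where $\gamma$ or $\gamma_*$ equals $1$. Elsewhere they follow at once if $R$ or $R'$ satisfies the first alternative; for $\beta$ use $\beta\le\norm R^{1/2}(\tr R)^{1/2}$. Under the second alternative we may insert $\Pi$ or $\tilde\Pi$ next to every factor $R^{1/2}$, $\tilde R^{1/2}$ and $K$, at the cost of an error of the permitted size. The first bound then follows from Lemma \ref{lem:weak} with $B=1$. For $\beta$, split $M$ as in \eqref{eq:split} and put $B_j=\operatorname{diag}(\bar\theta_{1j},\dots,\bar\theta_{nj})$. Cauchy--Schwarz over the columns gives
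\[
\Big|\sum_{i,j}\bar\theta_{ij}(\Pi R^{1/2}M_1)_{ij}(\Pi K)_{ij}\Big|\le\max_j\norm{\Pi B_j\bar\Pi}\,\norm{R^{1/2}M_1}_2\norm K_2\prec n^{-1/72}\tr R .
\]
The part containing $M_2$ is treated in the same way, with rows in place of columns.
\end{proof}

\end{document}
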